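\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\lag}{\mathfrak{l}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}
\title{Cluster structures on symmetric spaces\\ and their quantizations}
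\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Cox ring of every symmetric space $G/K$ of a simply connected complex semisimple group is an upper cluster algebra compatible with the standard Poisson bracket. When $K$ is semisimple, this ring is the ring of regular functions on $G/K$, and we prove that its quantization is a quantum upper cluster algebra. The construction does not use the classification of symmetric spaces. It applies to any normal variety with trivial class group on which a Borel subgroup has a Poisson action with an open orbit.
\end{abstract}

\tableofcontents

\section{Introduction}
The subject of this article is the following problem:
\begin{quote}
\emph{Does every symmetric space $G/K$ carry a cluster structure that is compatible with the standard Poisson bracket and whose upper cluster algebra is the whole coordinate ring? Is the same true after quantization?}
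\end{quote}
A group $G_1$ is the symmetric space $(G_1\times G_1)/G_1$, and in this case the problem goes back to Berenstein, Fomin and Zelevinsky~\cite{BFZ,BZ}. If $G/K$ has nontrivial line bundles, we take its coordinate ring to be the Cox ring, as is customary for flag varieties.

\paragraph{Progress on the problem.} The following cases were known.
\begin{itemize}
\item For a simply connected simple group, the seeds come from~\cite{BFZ}. The upper cluster algebra was identified with the coordinate ring by Qin and Yakimov~\cite{QY}, who also treat the quantum case; see also Oya~\cite{Oya}.
\item The spaces $\SL_n/\SO_n$, $\SL_{2n}/\Sp_{2n}$, $E_6/F_4$ and the smooth affine quadrics are level sets of a frozen variable in an abelian unipotent radical. They inherit seeds from the cluster structures on Schubert cells~\cite{GLS,GYq,GYp}.
\item Ye~\cite{Ye} has recently constructed cluster structures on $\SL_n/\SO_n$ and on its strata, and has shown that they are compatible with a Poisson bracket.
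\end{itemize}
We know of no construction for a general symmetric space, for instance for $\Sp_{2n}/(\Sp_{2m}\times\Sp_{2n-2m})$, for $F_4/\mathrm{Spin}_9$, or for the symmetric spaces of $E_8$.

\paragraph{Symmetric spaces.} Let $G$ be a simply connected complex semisimple group, $\theta\neq\mathrm{id}$ an involution of $G$, and $K:=G^\theta$. The group $K$ is connected and reductive; set $K':=[K,K]$. We assume that the pair $(G,K)$ is \emph{irreducible}: either $G$ is simple, or $\theta$ interchanges the two simple factors of $G$. The general case follows by taking products. There are two possibilities. Either $K=K'$, or $K$ is a Levi subgroup of a maximal parabolic subgroup (the \emph{Hermitian} case). In both cases $\OO(G/K')$ is the Cox ring of $G/K$, and for a suitable Borel subgroup $B$ with maximal torus $T$ the standard Poisson--Lie bracket of $G$ descends to $G/K'$ (see Section~\ref{s:sym}).

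\paragraph{Main results and the outline of the paper.} Our first theorem solves the classical problem.

\begin{theorem}\label{t:main}
Let $(G,K)$ be an irreducible symmetric pair. There exists a cluster structure $\mathcal C$ of geometric type on $G/K'$ such that
\begin{enumerate}[(i)]
\item The exchange matrix has full rank, and if $K$ is semisimple, the number of frozen variables is $\rank G$;
\item All cluster variables are regular, and $\OO(G/K')$ equals the upper cluster algebra $\bar{\mathcal A}(\mathcal C)$, in which no frozen variable is inverted;
\item The left action of $T$ induces a global toric action on $\mathcal C$;
\item The standard Poisson bracket on $G/K'$ is compatible with $\mathcal C$.
\end{enumerate}
\end{theorem}

We derive it from a statement that does not mention an involution.

\begin{theorem}\label{t:general}
Let $B$ be a Borel subgroup of a connected complex reductive group, with its standard Poisson--Lie structure. Let $X$ be an irreducible normal Poisson variety with trivial divisor class group. Suppose that $B$ has a Poisson action on $X$ with an open orbit. Then $\OO(X)$ is the upper cluster algebra of a cluster structure of full rank that is compatible with the Poisson bracket, and a maximal torus of $B$ induces a global toric action on it.
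\end{theorem}

In the quantum case we prove the following.

\begin{theorem}\label{t:quantum}
Let $(G,K)$ be an irreducible symmetric pair with $K$ semisimple. Over the algebraic closure of $\C(q)$, the quantum symmetric space $\OO_q(G/K)$ is a quantum upper cluster algebra with $\rank G$ frozen variables, none of which is inverted.
\end{theorem}

Section~\ref{s:back} collects known results. The initial extended cluster is described in Section~\ref{s:descr}, and Sections~\ref{s:logcan} and~\ref{s:complete} prove Theorem~\ref{t:general}. In Section~\ref{s:sym} we deduce Theorem~\ref{t:main} and give applications to wonderful compactifications and spherical conjugacy classes. Theorem~\ref{t:quantum} is proved in Section~\ref{s:quantum}, and Section~\ref{s:ex} contains two examples.

\paragraph{A rough description of the initial extended seed.} The Poisson bracket determines an isomorphism between the open $B$-orbit and the product of a Schubert cell with a torus. The initial extended cluster consists of the equations $f_i$ of the $B$-stable prime divisors, of generators of the group of units, and of the standard cluster variables of the Schubert cell with their zeros and poles along the divisors $f_i=0$ cleared. On the open orbit, the $f_i$ are invertible frozen variables. On $X$, some of them have to be unfrozen; on $G/K$ with $K$ semisimple, all of them do.

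\paragraph{The method and its sources.} The plan of the proof is taken from Voloshyn's work on the Drinfeld double of $\GL_n$~\cite{V}, which builds on~\cite{GSVp}. There two cluster structures are compared by a \emph{birational quasi-isomorphism}. Such a map becomes an isomorphism after a marked variable is inverted, and it multiplies the other variables by powers of the marked one, as in~\cite{Fraser}. The marked variable is frozen on one side and mutable on the other. Completeness is thereby reduced to the mutation at the marked variable, which in the base case of~\cite{V} is handled by determinantal identities.

Our marked variables are the $f_i$. We replace the determinantal identities with Lemma~\ref{l:unfreeze}, which shows that the Poisson bracket forces a binomial exchange relation and determines all Laurent polynomials that are regular along $f_i=0$. Reading the exchange matrix from the bracket and the torus weights is an idea from~\cite{GSVb,GYq,GYp}, and the geometric picture behind the lemma is the description of mutations by blow-ups in~\cite{GHK}. The way we clear poles is Francone's minimal monomial lifting~\cite{Francone}, in which the new variables stay frozen.

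\paragraph{Future work.} We do not prove that the upper cluster algebras coincide with the cluster algebras, and we do not treat the smaller strata considered in~\cite{Ye}. Theorem~\ref{t:quantum} leaves out the Hermitian case. The classical and the quantum seeds are obtained by parallel arguments; we expect their exchange matrices to coincide, but this is not proved here.

\section{Background}\label{s:back}
\subsection{Cluster structures}\label{s:clust}

\paragraph{Seeds.} An \emph{extended seed} consists of algebraically independent elements $x_1,\dots,x_n$, a set $I\subseteq[1,n]$ of \emph{mutable} indices, and an integer matrix $\tilde B$ with rows $b_k=(b_{k1},\dots,b_{kn})$, $k\in I$, whose $I\times I$ part is skew-symmetrizable. The other variables are \emph{frozen}. Some of them are declared invertible, and $J$ denotes the set of indices of the remaining frozen variables. The mutation in direction $k$ replaces $x_k$ with
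\[
x_k':=x_k^{-1}\bigl(x^{[b_k]_+}+x^{[-b_k]_+}\bigr).
\]
We set $y_k:=x^{b_k}$. The \emph{upper cluster algebra} $\bar{\mathcal A}$ consists of the elements that are, in every seed, Laurent polynomials over $\C$ with nonnegative powers of $x_j$ for $j\in J$. It contains all cluster variables by the Laurent phenomenon.

\paragraph{Upper bounds.} Let $\LL$ be the ring of Laurent polynomials in $x_1,\dots,x_n$, and let $\LL_k$ be the subring generated by $x_j^{\pm1}$, $j\ne k$. Set
\[
\RR_k:=\LL_k[x_k,x_k']\quad(k\in I),\qquad \RR_k:=\LL_k[x_k]\quad(k\in J).
\]
\begin{proposition}\label{p:bound}
If $\tilde B$ has full rank, then $\bar{\mathcal A}=\LL\cap\bigcap_{k\in I\cup J}\RR_k$.
\end{proposition}
For $J=\emptyset$ this is~\cite[Corollary~1.9 and Lemma~4.1]{BFZ}. The general case follows: no exchange binomial is divisible by a frozen variable, so the order of an element in that variable is the same in all seeds.

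\paragraph{Poisson brackets and toric actions.} The variables are \emph{log-canonical} if $\{x_i,x_j\}=\omega_{ij}x_ix_j$ for a constant matrix $\Omega=(\omega_{ij})$. A bracket is \emph{compatible} with a cluster structure if all extended clusters are log-canonical. An action of a torus is a \emph{global toric action} if the variables of all seeds are eigenfunctions. We write $\varepsilon_1,\dots,\varepsilon_n$ for the standard basis of $\Z^n$.

\begin{proposition}[{\cite[Theorem~4.5 and Lemma~5.3]{GSVb}}]\label{p:compat}
If the initial variables are log-canonical and $b_k\Omega=d_k\varepsilon_k$ with $d_k\neq0$ for all $k\in I$, then the bracket is compatible. If the initial variables are eigenfunctions of a torus and all $y_k$ are invariant, then the torus induces a global toric action.
\end{proposition}

\paragraph{Quantum seeds.} In a quantum seed~\cite{BZ}, the ring $\LL$ is a quantum torus with relations $x_ix_j=q^{\omega_{ij}}x_jx_i$, and $b_k\Omega=d_k\varepsilon_k$ with $d_k>0$ for $k\in I$. We allow $\omega_{ij}\in\mathbb Q$, which amounts to replacing $q$ with one of its roots. The mutated variable has the form
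\begin{equation}\label{eq:qmut}
x_k'=x_k^{-1}(y_k-\gamma_k)\,m_k,
\end{equation}
where $y_k$ is the ordered monomial $x^{b_k}$, $m_k$ is a unit of $\LL_k$, and $\gamma_k$ is a nonzero scalar determined by $\Omega$ and $b_k$. Proposition~\ref{p:bound} holds in this setting by~\cite[Section~5]{BZ}.

\subsection{Poisson homogeneous spaces}
\paragraph{The standard structure.} Let $G$ be a connected reductive group, $B=TU$ a Borel subgroup, and $\g=\nn_-\oplus\ttt\oplus\nn$. Let $\langle\,,\rangle$ be the trace form of a faithful representation of $\g$, taken to be nondegenerate. Choose root vectors with $\langle e_\alpha,e_{-\alpha}\rangle=1$, and set
\[
r:=\frac12\sum_{\alpha>0}(e_\alpha\otimes e_{-\alpha}-e_{-\alpha}\otimes e_\alpha),\qquad \pi_{\st}:=r^R-r^L,
\]
where $r^R$ and $r^L$ are the right- and left-invariant extensions of $r$. The group $B$ and the derived groups of the standard Levi subgroups are Poisson--Lie subgroups, and $\pi_{\st}$ vanishes on $T$. An action of $G$ or $B$ on a Poisson variety $(X,\pi)$ is \emph{Poisson} if
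\begin{equation}\label{eq:action}
\pi(gp)=g_*\pi(p)+p_*\pi_{\st}(g),
\end{equation}
where $p_*$ is the differential of the map $g\mapsto gp$.

\paragraph{Drinfeld subalgebras.} The double of the Lie bialgebra $\bb$ is $\mathfrak d=\g\oplus\ttt$, with a multiple of the form $\langle a,a'\rangle-\langle h,h'\rangle$. If $a_0$ denotes the $\ttt$-component of $a$, then
\[
\bb=\{(a,a_0)\mid a\in\ttt\oplus\nn\},\qquad \bb^*=\{(a,-a_0)\mid a\in\nn_-\oplus\ttt\}.
\]
In particular, the annihilator of $\ttt$ in $\bb^*$ is $\nn_-\oplus0$. Let $(X_0,\pi)$ be a Poisson variety with a transitive Poisson action of $B$. For $p\in X_0$ with stabilizer $\bb_p$, identify $T_p^*X_0$ with the annihilator of $\bb_p$ in $\bb^*$, and set
\begin{equation}\label{eq:lag}
\lag_p:=\{a+\xi\mid a\in\bb,\ \xi\in T_p^*X_0,\ \pi^\#(\xi)=a\cdot p\}.
\end{equation}
\begin{theorem}[Drinfeld~\cite{Dr}; see also~\cite{EL1}]\label{t:drinfeld}
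The space $\lag_p$ is a Lie subalgebra of $\mathfrak d$. It satisfies $\lag_p^\perp=\lag_p$, $\lag_p\cap\bb=\bb_p$, and $\lag_{bp}=\Ad_b\lag_p$ for $b\in B$.
\end{theorem}

\subsection{Schubert cells}\label{s:cells}
Assume that the derived group of $G$ is simply connected. Let $w=s_{i_1}\cdots s_{i_\ell}$ be a reduced expression, $w_j:=s_{i_1}\cdots s_{i_j}$, and $U_w:=U\cap wU_-w^{-1}$. We use the generalized minors $\Delta_{u\lambda,v\lambda}$ and the representatives $\dot s_i$ of~\cite{FZ}, and we denote the fundamental weights by $\varpi_i$. Define
\[
\Phi_j:=\Delta_{\varpi_{i_j},\,w_j\varpi_{i_j}},\qquad \varphi_j:=\Phi_j|_{U_w},\qquad 1\le j\le\ell.
\]
Each $\Phi_j$ is invariant under right translations by $U\cap wUw^{-1}$. Set
\[
g_j:=\exp(a_1e_{i_1})\dot s_{i_1}\cdots\exp(a_je_{i_j})\dot s_{i_j}.
\]
The map $(a_1,\dots,a_\ell)\mapsto g_\ell\dot w^{-1}$ identifies $\C^\ell$ with $U_w$, and $\varphi_j=\Delta_{\varpi_{i_j},\varpi_{i_j}}(g_j)$. Let $j^-$ be the largest index $h<j$ with $i_h=i_j$; if there is none, put $\varphi_{j^-}:=1$. Then
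\begin{equation}\label{eq:triang}
\varphi_j=\varphi_{j^-}\,a_j+\psi_j(a_1,\dots,a_{j-1}),\qquad \psi_j:=\Delta_{\varpi_{i_j},\,s_{i_j}\varpi_{i_j}}(g_{j-1}).
\end{equation}
The next lemma is well known (see~\cite{KZ,GYp}); we recall the proof.

\begin{lemma}\label{l:cells}
\begin{enumerate}[(i)]
\item The $\varphi_j$ are pairwise coprime irreducible polynomials, and they map the set $\varphi_1\cdots\varphi_\ell\ne0$ isomorphically onto $(\C^*)^\ell$.
\item The functions $\Phi_j$ and the characters of $B$ are log-canonical on $(B,\pi_{\st})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The last claim follows from~\eqref{eq:triang}. For the first, use induction on $j$ and put $i:=i_j$. By~\cite[Theorem~1.17]{FZ}, the expression
\[
\varphi_{j^-}\,\Delta_{s_i\varpi_i,s_i\varpi_i}(g_{j-1})-\psi_j\,\Delta_{s_i\varpi_i,\varpi_i}(g_{j-1})
\]
is a monomial in the $\varphi_h$ with $h<j$ and $i_h\neq i$. Hence $\varphi_{j^-}$ and $\psi_j$ are coprime, and $\varphi_j$ is irreducible. It is the first of the $\varphi_h$ to involve $a_j$, so it is coprime with the previous ones.

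(ii) Adding an invariant tensor to $r$ does not change $\pi_{\st}$, so we may replace $r$ with $\sum_{\alpha>0}e_\alpha\otimes e_{-\alpha}+r_0$, where $r_0\in\ttt\otimes\ttt$. Consider the bracket of $\Delta_{\lambda,w_j\lambda}$ and $\Delta_{\mu,w_k\mu}$ for dominant $\lambda,\mu$ and $0\le j\le k$. The term $e_\alpha\otimes e_{-\alpha}$ contributes nothing to $r^R$, since the second minor is left $U_-$-invariant. It contributes nothing to $r^L$, since $w_j^{-1}\alpha>0$ or $w_k^{-1}\alpha<0$. The term $r_0$ gives a multiple of the product. The characters of $B$ are ratios of minors with $j=0$.
\end{proof}

\section{Description of the initial extended cluster}\label{s:descr}
In Sections~\ref{s:descr}--\ref{s:complete}, $X$ is as in Theorem~\ref{t:general} and $X_0\subseteq X$ is the open $B$-orbit. Passing to a finite cover of $G$, we assume that its derived group is simply connected.

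\subsection{The open orbit}
\begin{proposition}\label{p:orbit}
For every $p\in X_0$ there is a unique Borel subalgebra $\bb(p)\subseteq\g$, with nilradical $\nn(p)$, such that
\begin{equation}\label{eq:sandwich}
\nn(p)\oplus0\subseteq\lag_p\subseteq\bb(p)\oplus\ttt.
\end{equation}
The map $p\mapsto\bb(p)$ is a $B$-equivariant morphism onto a Schubert cell $BwB/B$. If $\bb(o)=\Ad_w\bb$, then the stabilizer of $o$ is $T_o(U\cap wUw^{-1})$ for a closed subgroup $T_o\subseteq T$, and $\pi(o)\in\bigwedge^2(\ttt\cdot o)$.
\end{proposition}
\begin{proof}
Let $\mathfrak q$ be the projection of $\lag_p$ to $\g$. Then $[\mathfrak q,\mathfrak q]\oplus0=[\lag_p,\lag_p]\subseteq\lag_p$. Since $\lag_p$ is isotropic, $[\mathfrak q,\mathfrak q]$ is orthogonal to $\mathfrak q$. By Cartan's criterion $\mathfrak q$ is solvable, so it lies in a Borel subalgebra $\bb(p)$. The space $\nn(p)\oplus0$ is orthogonal to $\lag_p$ and therefore lies in $\lag_p$. This proves~\eqref{eq:sandwich}. It also gives uniqueness, because $\nn(p)\subseteq\mathfrak q$ lies in only one Borel subalgebra. By Theorem~\ref{t:drinfeld} the map is equivariant, hence a morphism onto a $B$-orbit in the flag variety.

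The stabilizer of $o$ lies in $B\cap wBw^{-1}=T(U\cap wUw^{-1})$. Its Lie algebra $\lag_o\cap\bb$ contains $\nn\cap\nn(o)$, so the stabilizer has the stated form. Finally, the covectors at $o$ that annihilate $\ttt\cdot o$ are the elements of $\nn_-$ orthogonal to $\nn\cap\nn(o)$, that is, the elements of $\nn_-\cap\nn(o)$. They lie in $\lag_o$, so by~\eqref{eq:lag} they are killed by $\pi^\#$.
\end{proof}

\subsection{The birational map $\mathcal U$ and the variables}
Fix $w$ and $o$ as in Proposition~\ref{p:orbit} and a reduced expression for $w$. Let $S:=T/T_o$, and let $\Lambda$ be the character lattice of $S$. By the proposition, the map
\[
\mathcal U:U_w\times S\to X,\qquad \mathcal U(u,t):=ut\cdot o,
\]
is an isomorphism onto $X_0$. We use it to regard the functions $\varphi_j(u)$ and $t^\lambda$, $\lambda\in\Lambda$, as rational functions on $X$. All of them are eigenfunctions of $T$.

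Let $E_1,\dots,E_m$ be the prime divisors in $X\setminus X_0$. Since the class group is trivial, $E_i$ is the divisor of a regular function $f_i$. This function is a unit on $X_0$, so after rescaling $f_i=t^{\lambda_i}$. Hence the homomorphism $(\ord_{E_1},\dots,\ord_{E_m}):\Lambda\to\Z^m$ is onto. A basis of its kernel gives units $c_1,\dots,c_s$ of $\OO(X)$, and the $f_i$ together with the $c_h$ form a basis of the character group of $S$. Set
\begin{equation}\label{eq:lift}
x_j:=\varphi_j\prod_{i=1}^m f_i^{-\ord_{E_i}(\varphi_j)},\qquad 1\le j\le\ell.
\end{equation}
The \emph{initial extended cluster} is
\[
(x_1,\dots,x_n):=(x_1,\dots,x_\ell,\ f_1,\dots,f_m,\ c_1,\dots,c_s).
\]
Formula~\eqref{eq:lift} plays the role of the formulas for $\mathcal U^*$ in~\cite[Section~5.1]{V}, with the $f_i$ as the marked variables.

By Lemma~\ref{l:cells}(i), the $x_k$ are algebraically independent and $\OO(X)\subseteq\LL$. For $k\le\ell+m$ the divisor of $x_k$ is a prime divisor $D_k$, and these divisors are distinct. In particular, all $x_k$ are regular. Let $\OO_k$ be the local ring of $X$ at the generic point of $D_k$. It is a discrete valuation ring with uniformizer $x_k$, it contains $\LL_k$, and it is closed under the Poisson bracket. Since $X$ is normal,
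\begin{equation}\label{eq:normal}
\OO(X)=\LL\cap\bigcap_{k\le\ell+m}\OO_k.
\end{equation}

\section{Log-canonicity in the initial cluster}\label{s:logcan}
\begin{proposition}\label{p:logcan}
The initial extended cluster is log-canonical.
\end{proposition}
\begin{proof}
It suffices to treat the functions $\varphi_j$ and $t^\lambda$. Under the map $b\mapsto b\cdot o$, the function $t^\lambda$ pulls back to a character of $B$, and $\varphi_j$ pulls back to the product of $\Phi_j$ and a character. Apply~\eqref{eq:action} with $p=o$. The term with $\pi_{\st}$ contributes a constant multiple of the product of the two functions by Lemma~\ref{l:cells}(ii). So does the term with $\pi(o)$, because $\pi(o)\in\bigwedge^2(\ttt\cdot o)$ and the pullbacks are eigenfunctions for right translations by $T$.
\end{proof}

Let $\Omega$ be the coefficient matrix of the bracket, and let $W$ be the matrix whose $k$th row is the $T$-weight of $x_k$.

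\begin{proposition}\label{p:nondeg}
At a general point $p\in X_0$, no nonzero covector annihilates $\ttt\cdot p$ and lies in $\ker\pi^\#$. Consequently, every $T$-invariant rational Casimir is constant, and the only $a\in\C^n$ with $a\Omega=0$ and $aW=0$ is $a=0$.
\end{proposition}
\begin{proof}
Such a covector lies in $\nn_-\oplus0$ and in $\lag_p$, hence in $\nn_-\cap\bb(p)$ by~\eqref{eq:sandwich}. This intersection is zero if $\bb(p)$ belongs to the open cell $U_-B/B$, and every Schubert cell $BwB/B$ meets the open cell. The last claim follows by taking the covector $\sum_ka_k\,d\log x_k$.
\end{proof}

\section{Regularity and completeness}\label{s:complete}
\subsection{Unfreezing one variable}
For $k\le\ell+m$, define the lattice
\begin{equation}\label{eq:Z}
Z_k:=\{a\in\Z^n\mid a_k=0,\ \ aW=0,\ \ (a\Omega)_j=0\text{ for }j\ne k\}.
\end{equation}
By Proposition~\ref{p:nondeg}, the linear function $a\mapsto(a\Omega)_k$ is injective on $Z_k\otimes\C$. Hence $Z_k$ has rank at most one. Let $I_k\subset\LL_k$ be the prime ideal of Laurent polynomials that vanish on $D_k$.

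\begin{lemma}\label{l:unfreeze}
Exactly one of the following holds.
\begin{enumerate}[(i)]
\item $I_k=0$ and $\LL\cap\OO_k=\LL_k[x_k]$. In this case $\{x_k,\OO(X)\}\subseteq x_k\OO(X)$.
\item $Z_k=\Z b_k$ with $b_k\Omega=d_k\varepsilon_k$ and $d_k\ne0$. Moreover, for $y_k:=x^{b_k}$ and some $\gamma_k\in\C^*$,
\[
I_k=(y_k-\gamma_k)\LL_k,\qquad \LL\cap\OO_k=\LL_k\Bigl[x_k,\ \frac{y_k-\gamma_k}{x_k}\Bigr].
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $I_k=0$. Then the nonzero terms of a sum $\sum_ih_ix_k^i$ with $h_i\in\LL_k$ have distinct orders along $D_k$. The sum lies in $\OO_k$ exactly when no negative power of $x_k$ occurs. In particular, $\OO(X)\subseteq\LL_k[x_k]$. By log-canonicity, $\{x_k,h\}$ then vanishes on $D_k$ for every $h\in\OO(X)$. This gives~(i).

Suppose that $I_k\ne0$. For $j\ne k$, the derivation $x_j^{-1}\{\,\cdot\,,x_j\}$ preserves $\LL_k$ and $\OO_k$ and multiplies $x_k$ by a constant. It therefore preserves $I_k$, and so does $T$. All these operators act diagonally on monomials, and their joint eigenspaces in $\LL_k$ have the form $x^a\,\C[Z_k]$, where $\C[Z_k]$ is the span of the monomials with exponents in $Z_k$. Hence $I_k$ is generated by $I_k\cap\C[Z_k]$, which is a nonzero prime ideal of $\C[Z_k]$. It follows that $Z_k$ has rank one and that $I_k=(y_k-\gamma_k)\LL_k$ for a generator $b_k$ of $Z_k$ and some $\gamma_k\neq0$. The number $d_k:=(b_k\Omega)_k$ is nonzero.

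Write $y_k-\gamma_k=x_k^e\,h$ with $e\ge1$ and $h$ a unit of $\OO_k$. Then
\[
d_k\,y_kx_k=\{y_k,x_k\}=x_k^e\,\{h,x_k\}.
\]
The left-hand side has order one and $\{h,x_k\}\in\OO_k$, so $e=1$. Thus the order along $D_k$ of any element of $\LL_k$ equals the multiplicity with which $y_k-\gamma_k$ divides it.

Finally, the derivation $y_k^{-1}\{y_k,\cdot\,\}$ preserves $\LL\cap\OO_k$ and acts on $\LL_kx_k^i$ as the scalar $i\,d_k$. These scalars are distinct, so $\sum_ih_ix_k^i$ lies in $\OO_k$ if and only if each term does. For $i>0$, the term $h_{-i}x_k^{-i}$ lies in $\OO_k$ if and only if $(y_k-\gamma_k)^i$ divides $h_{-i}$. This gives~(ii).
\end{proof}

\subsection{The final proof}
\begin{proof}[Proof of Theorem~\ref{t:general}]
Let $J$ and $I$ be the sets of indices $k\le\ell+m$ for which cases (i) and (ii) of Lemma~\ref{l:unfreeze} hold, respectively. Declare $c_1,\dots,c_s$ to be invertible frozen variables, and let $\tilde B$ be the matrix with rows $b_k$, $k\in I$. The equations $b_k\Omega=d_k\varepsilon_k$ show that $\tilde B$ has full rank.

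Replacing $(b_k,d_k,\gamma_k)$ with $(-b_k,-d_k,\gamma_k^{-1})$ does not affect the lemma, so we may assume that the argument of every $d_k$ lies in $[0,\pi)$. Since $\Omega$ is skew-symmetric,
\[
d_kb_{lk}=b_k\Omega\, b_l^{T}=-d_lb_{kl},\qquad k,l\in I.
\]
If $b_{kl}\ne0$, then $d_k/d_l$ is real and hence positive. Therefore $|d_k|\,b_{lk}=-|d_l|\,b_{kl}$ for all $k,l\in I$, and the $I\times I$ part of $\tilde B$ is skew-symmetrizable.

The rows $b_k$ are linearly independent, so we can multiply the variables by nonzero constants to make all $\gamma_k$ equal to $-1$. Lemma~\ref{l:unfreeze} now says that $\LL\cap\OO_k=\RR_k$ for every $k\in I\cup J$. By~\eqref{eq:normal} and Proposition~\ref{p:bound}, $\OO(X)=\bar{\mathcal A}$. In particular, all cluster variables are regular. The compatibility and the toric action follow from Proposition~\ref{p:compat} and~\eqref{eq:Z}.
\end{proof}

\begin{lemma}\label{l:frozen}
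For $j\le\ell$, the variable $x_j$ is frozen if and only if $i_h\ne i_j$ for all $h>j$.
\end{lemma}
\begin{proof}
We have $I_j=0$ if and only if the functions $\varphi_h$, $h\ne j$, are algebraically independent on the hypersurface $\varphi_j=0$ in $\C^\ell$. If the letter $i_j$ does not occur again, then~\eqref{eq:triang} can be solved for $a_1,\dots,a_\ell$ with $\varphi_j=0$ and with arbitrary nonzero values of the other $\varphi_h$. So these functions are independent. Otherwise $j=k^-$ for some $k$. By~\eqref{eq:triang}, on the hypersurface the $k-1$ functions $\varphi_h$ with $h\le k$, $h\ne j$, depend only on $(a_1,\dots,a_{k-1})$. This point ranges over a variety of dimension $k-2$, so they are dependent.
\end{proof}

\section{Case of symmetric spaces}\label{s:sym}
We now prove Theorem~\ref{t:main}. For the structure theory of symmetric spaces we refer to~\cite{DCP} and~\cite[Section~26]{Ti}. We take $\langle\,,\rangle$ to be the Killing form. The variety $X:=G/K'$ is smooth and affine, and its units are constant. Its class group is the character group of $K'$, which is trivial.

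\subsection{The Hermitian case}
Choose $B$ so that $K$ is a standard Levi subgroup. Then $K'$ is a Poisson--Lie subgroup, and $\pi_{\st}$ descends to $X$. The torus $K/K'$ acts on $X$ on the right by Poisson automorphisms, since $K=TK'$. Thus $X$ carries a Poisson action of the reductive group $G\times K/K'$. The Borel subgroup $B\times K/K'$ has an open orbit in $X$, because $B$ has an open orbit in $G/K$. Theorem~\ref{t:general} now gives Theorem~\ref{t:main} in this case.

\subsection{The case of a semisimple $K$}\label{s:ss}
Write $\g=\mathfrak k\oplus\mathfrak p$ for the eigenspace decomposition of $\theta$. One can choose a $\theta$-stable torus $T$ and a Borel subgroup $B\supseteq T$ so that for every positive root $\alpha$, either $\theta\alpha<0$ or $\theta$ fixes $e_{\pm\alpha}$. The roots of the second kind are the positive roots of a standard Levi subgroup $L$, which contains no simple factor of $G$. Let $P\supseteq B$ be the corresponding parabolic subgroup, $U_P$ its unipotent radical, and $\nn_L:=\nn\cap\mathrm{Lie}(L)$. The $B$-orbit of $o:=eK$ is open, and $\bb_o=\ttt^\theta\oplus\nn_L$.

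\paragraph{The Poisson structure.} Define a bivector field on $X$ by $\pi(p):=p_*r$ (compare~\cite{EL1,FL}). It satisfies~\eqref{eq:action}. The Schouten bracket $[\pi,\pi]$ is proportional to the image of the invariant trivector dual to $\langle a,[b,c]\rangle$. This image is zero, because $T_o^*X=\mathfrak p$ and $[\mathfrak p,\mathfrak p]\perp\mathfrak p$. Hence $\pi$ is Poisson.

The part of $r$ that comes from the roots of $L$ lies in $\bigwedge^2\mathfrak k$. The rest changes sign under $\theta$, so it lies in $\mathfrak k\wedge\mathfrak p$. Therefore $\pi(o)=0$, and by~\eqref{eq:action}, $\pi$ is the pushforward of $\pi_{\st}$. Theorem~\ref{t:general} applies, and it remains to count the frozen variables.

\begin{lemma}\label{l:color}
For every $i$, the Hamiltonian vector field of $f_i$ does not vanish on $E_i$. In particular, $f_i$ is mutable.
\end{lemma}
\begin{proof}
Let $p$ be a general point of $E_i$, and define $\xi\in\g$ by $\langle\xi,a\rangle=d_pf_i(a\cdot p)$. Then $\xi\ne0$, and $\xi$ is orthogonal to the stabilizer $\g_p$. The form is nondegenerate on $\g_p$, so $\xi\cdot p\ne0$. Since $E_i$ is $B$-stable, $\xi\in\bb^\perp=\nn$. The contraction of $r$ with an element $\xi\in\nn$ is $-\xi/2$. Hence $\pi^\#(d_pf_i)=\pm\frac12\,\xi\cdot p\ne0$, which excludes case (i) of Lemma~\ref{l:unfreeze}.
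\end{proof}

Since $\pi(o)=0$, the subalgebra $\lag_o$ is the sum of $\bb_o$ and its annihilator. It contains $\nn_L$ and all $e_{-\alpha}$ with $\alpha$ a root of $U_P$. These span the nilradical of $\Ad_w\bb$ for $w=w_Lw_0$, where $w_L$ and $w_0$ are the longest elements of the Weyl groups of $L$ and $G$. So $o$ and $w$ are as in Proposition~\ref{p:orbit}, and $U_w=U_P$. The highest root of each simple factor is a root of $U_P$, so every simple reflection occurs in $w$. By Lemmas~\ref{l:frozen} and~\ref{l:color}, there are $\rank G$ frozen variables. This completes the proof of Theorem~\ref{t:main}.

\subsection{Related varieties}
\begin{corollary}
The following rings are upper cluster algebras of full rank:
\begin{enumerate}[(i)]
\item The Cox ring of the wonderful compactification of $G/N_G(K)$, for $K$ semisimple;
\item The ring of regular functions on a spherical conjugacy class of a simply connected semisimple group, if the centralizer has no nontrivial characters.
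\end{enumerate}
\end{corollary}
\begin{proof}
(i) By~\cite{Br}, the Cox ring is finitely generated and factorial, and its spectrum is a spherical variety for the product of $G$ and a torus. The stabilizer in $\g$ of a general point is conjugate to $\mathfrak k$. The computation of $[\pi,\pi]$ above shows that $p\mapsto p_*r$ is Poisson, so Theorem~\ref{t:general} applies.

(ii) The assumption on the centralizer says that the class group is trivial. Conjugacy classes are Poisson submanifolds for the Semenov-Tian-Shansky bracket, and the conjugation action of $(G,\pi_{\st})$ on them is Poisson~\cite{EL2}. Theorem~\ref{t:general} applies again.
\end{proof}

\section{Case of quantum symmetric spaces}\label{s:quantum}
We keep the notation of Section~\ref{s:ss}. There are no variables $c_h$, so $\lambda_1,\dots,\lambda_m$ is a basis of $\Lambda$. Let $\Lambda^+$ be the monoid that it generates. Its elements are the lowest weights of the irreducible $G$-modules with a nonzero $K$-fixed vector. They are orthogonal to the roots of $L$, and $\lambda_1+\dots+\lambda_m$ is orthogonal to no other root.

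\subsection{Setup}
Let $\Bbbk$ be the algebraic closure of $\C(q)$ in the field of Puiseux series in $q-1$. Let $R\subset\Bbbk$ be the valuation ring of series without a pole at $q=1$. We use the following standard facts~\cite{Jo}.
\begin{itemize}
\item The algebra $\OO_q(G)=\bigoplus_VV^*\otimes V$ is spanned by the matrix coefficients $c_{\xi,v}$ of the irreducible modules $V$ of type one.
\item Its quotient $\OO_q(B)$ is bigraded by left and right weights, with finite-dimensional components. It contains the characters $t^\lambda$. For a suitable normalization of the form, $t^\lambda a=q^{\langle\lambda,\mu-\nu\rangle}a\,t^\lambda$ if $a$ has bidegree $(\mu,\nu)$.
\item Both algebras have free $R$-forms that respect these decompositions and the restriction map, and that reduce at $q=1$ to $\OO(G)$ and $\OO(B)$. The element $(ab-ba)/(q-1)$ reduces to a fixed nonzero multiple of the standard bracket.
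\end{itemize}
For a subspace $E$, we write $E_R$ for its intersection with the $R$-form, and we denote reduction at $q=1$ by a bar. Since $R$ is a valuation ring, $\dim_\C\overline{E_R}=\dim_\Bbbk E$ whenever $E$ is finite-dimensional.

By a \emph{quantization of $G/K$} we mean a subalgebra $A\subset\OO_q(G)$ of the form $\bigoplus_VV^*\otimes V'$, with subspaces $V'\subseteq V$, such that $\overline{A_R}=\OO(G/K)$. The quantum symmetric space $\OO_q(G/K)$ is the algebra of invariants of Letzter's coideal subalgebra that specializes to $U(\mathfrak k)$. It is a quantization in this sense, because this coideal subalgebra has as many invariants in each irreducible module as $\mathfrak k$ has in the classical one~\cite{Le1,Le2}. We prove Theorem~\ref{t:quantum} for an arbitrary quantization $A$.

For $\lambda\in\Lambda^+$, let $V_\lambda$ be the module with lowest weight $\lambda$, let $v_\lambda$ be a lowest weight vector generating its $R$-form, and let $\xi_\lambda$ be the dual weight covector. Since $BK$ is dense in $G$, a nonzero $K$-fixed vector has a nonzero lowest weight component. Hence $A=\bigoplus_{\lambda\in\Lambda^+}V_\lambda^*\otimes\kappa_\lambda$, where $\kappa_\lambda$ lies in the $R$-form and $\xi_\lambda(\kappa_\lambda)=1$. In this section $f_i\in A_R$ denotes the matrix coefficient $c_{\xi_\lambda,\kappa_\lambda}$ with $\lambda=\lambda_i$. It restricts to $t^{\lambda_i}$ on $B$, and $\bar f_i$ is the equation of $E_i$.

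We shall use the following remark twice. Suppose that $A$ is contained in an algebra in which an element $M\in A$ is invertible and conjugation by $M$ is diagonalizable. Then every $a\in A$ satisfies a relation $M^Na+\sum_{i<N}\beta_iM^iaM^{N-i}=0$ with $\beta_i\in\Bbbk$, and therefore
\begin{equation}\label{eq:ore}
aM^{-1}\in M^{-N}A.
\end{equation}

\subsection{The open orbit}
Let $\mathcal N\subset\OO_q(B)$ be the span of the elements $c_{\xi,v_\lambda}t^{-\lambda}$, where $\lambda\in\Lambda^+$ and $\xi\in V_\lambda^*$. This is the quantized coordinate ring of the open cell $U_P$ in the partial flag variety of type $L$. By~\cite{Ya}, it is isomorphic, compatibly with the weight grading, to a quantum Schubert cell algebra whose Weyl group element has length $\ell$ and involves all simple reflections. By~\cite[Theorems~8.2 and~10.1]{GYq}, $\mathcal N$ is therefore a quantum upper cluster algebra with $\rank G$ frozen variables, none inverted. Its initial variables, which we again denote by $\varphi_1,\dots,\varphi_\ell$, are homogeneous, and its monomials $y_j$ have weight zero. Set
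\[
\mathcal B:=\bigoplus_{\mu\in\Lambda}\mathcal N\,t^\mu\subset\OO_q(B).
\]
The next lemma is the quantum version of the map $\mathcal U$; for related results see~\cite{BS,HK}.

\begin{lemma}\label{l:qorbit}
The restriction $A\to\OO_q(B)$ is injective, and $\mathcal B=\bigcup_FF^{-1}A$, where $F$ runs over the monomials in $f_1,\dots,f_m$.
\end{lemma}
\begin{proof}
A nonzero element of $A$ can be rescaled so that it lies in $A_R$ and has a nonzero reduction. This reduction does not vanish on $B$, since $BK$ is dense. So the restriction is injective, and an element of $A$ lies in $A_R$ as soon as its restriction lies in the $R$-form.

Put $A':=\bigcup_FF^{-1}A$. By~\eqref{eq:ore} it is an algebra. It is graded by the left weight and stable under conjugation by $t^\mu$, $\mu\in\Lambda$. Hence it is also graded by the right weight modulo $\Lambda^\perp$. Every weight $\nu\ne\lambda$ of $V_\lambda$ satisfies $\langle\lambda,\nu-\lambda\rangle\ne0$. So $c_{\xi,v_\lambda}$ is a homogeneous component of $c_{\xi,\kappa_\lambda}$ for this grading, and $\mathcal B\subseteq A'$.

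By the first paragraph, $\overline{A'_R}\subseteq\OO(X_0)$. On the other hand, $\overline{\mathcal B_R}\supseteq\OO(X_0)$, since the classical functions $c_{\xi,v_\lambda}t^{-\lambda}$ span $\OO(U_P)$. As $\mathcal B$ is bigraded, we get $\dim(A'\cap E)\le\dim(\mathcal B\cap E)$ for every finite sum $E$ of bigraded components of $\OO_q(B)$. Thus $A'=\mathcal B$.
\end{proof}

\subsection{Coprimality}
Filter $A$ and $\OO(X)$ by assigning the degree $-\lambda(2\rho^\vee)$ to the summand indexed by $\lambda$. The pieces $A_{\le d}$ and $\OO(X)_{\le d}$ are finite-dimensional. The associated graded ring of $\OO(X)$ is a domain~\cite{Po}.

\begin{lemma}\label{l:prime}
Let $f$ be one of the $f_i$, and let $e>0$ be its degree.
\begin{enumerate}[(i)]
\item $fA\cap A_R=fA_R$ and $fA\cap A_{\le d}=fA_{\le d-e}$.
\item If $x,a\in A\setminus fA$ and $xf\in fA$, then $xa\notin fA$.
\end{enumerate}
\end{lemma}
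\begin{proof}
We have $\bar f\,\OO(X)\cap\OO(X)_{\le d}=\bar f\,\OO(X)_{\le d-e}$. Choose functions $\bar n_1,\bar n_2,\dots$ so that for every $d$, those of degree at most $d$ form a basis of a complement to this subspace in $\OO(X)_{\le d}$. Lift them to elements $n_h\in A_R$ of the same degrees. By Nakayama's lemma,
\[
(A_{\le d})_R=f\,(A_{\le d-e})_R\oplus\bigoplus_{\deg n_h\le d}Rn_h
\]
for all $d$. This gives (i).

In (ii), the hypotheses and the conclusion do not change if we add elements of $fA$ to $x$ and $a$; for $a$ this uses $xf\in fA$. So we may assume, after rescaling, that $x$ and $a$ lie in $\bigoplus_hRn_h$ and have nonzero reductions. Then $\bar x$ and $\bar a$ are not divisible by the prime element $\bar f$, and neither is their product. By (i), $xa\notin fA$.
\end{proof}

By Lemma~\ref{l:qorbit}, $t^\mu\varphi_j\in A$ for some $\mu\in\Lambda$. Divide this element on the left by the $f_i$ for as long as the result stays in $A$. The process stops, since each division lowers the degree. We obtain $x_j=t^{\mu_j}\varphi_j\in A$ with $x_j\notin f_iA$ for all $i$. Put $x_{\ell+i}:=f_i$ and $n:=\ell+m$. By Lemma~\ref{l:prime}(i), also $f_h\notin f_iA$ for $h\ne i$.

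The elements $x_1,\dots,x_n$ are homogeneous for the left weight and generate a quantum torus $\LL\supseteq\mathcal B\supseteq A$. Let $\Omega$ be its matrix of exponents and $W$ its matrix of weights.

\begin{lemma}\label{l:qnondeg}
The only $a\in\Z^n$ with $a\Omega=0$ and $aW=0$ is $a=0$.
\end{lemma}
\begin{proof}
Otherwise $z:=x^a$ is a nonconstant central element of weight zero. Choose a monomial $M$ such that $M$ and $zM$ lie in $A$. Choose $u,v\in A_R$ in the span of $M$ and $zM$ with linearly independent reductions. Since $z$ is central, $[u,h]\,v=[v,h]\,u$ for all $h\in A_R$. Dividing by $q-1$ and reducing, we find that $\bar u/\bar v$ is a nonconstant $T$-invariant Casimir. This contradicts Proposition~\ref{p:nondeg}.
\end{proof}

\subsection{Unfreezing and the final proof}
Fix $k>\ell$ and write $f:=x_k$. Let $\mathcal P_k\subset A$ be the subalgebra generated by the $x_j$ with $j\ne k$. Set $A_k:=\bigcup_MM^{-1}A$, where $M$ runs over the monomials in $\mathcal P_k$. By~\eqref{eq:ore}, $A_k$ is a subalgebra of $\LL$, and it contains $\LL_k[f]$. Every $x\in\mathcal P_k$ satisfies $xf\in fA$. If $a\in A$ and $Ma\in fA$, then repeated use of Lemma~\ref{l:prime}(ii) gives $a\in fA$. Hence
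\begin{equation}\label{eq:sat}
fA_k\cap A=fA.
\end{equation}

\begin{lemma}\label{l:qunfreeze}
There exist $\gamma\in\Bbbk^*$ and $b_k\in\Z^n$ with $b_{kk}=0$ and $b_k\Omega=d_k\varepsilon_k$, $d_k>0$, such that $A_k$ is generated by $\LL_k$, $f$ and $f^{-1}(y-\gamma)$, where $y:=x^{b_k}$.
\end{lemma}
\begin{proof}
Set $I_k:=\LL_k\cap fA_k$. This is a two-sided ideal of $\LL_k$, because conjugation by $f$ preserves $\LL_k$. It is homogeneous for the left weight. By~\eqref{eq:sat}, $I_k\cap\mathcal P_k=fA\cap\mathcal P_k$, so Lemma~\ref{l:prime}(ii) shows that $\LL_k/I_k$ is a domain.

Suppose that $I_k=0$. If $a=\sum_{i\ge-N}f^ih_i\in A$ with $h_i\in\LL_k$ and $N>0$, then $f^{N-1}a\in A_k$ gives $h_{-N}\in I_k=0$. Hence $A\subseteq\LL_k[f]$, and~\eqref{eq:sat} yields $Af\subseteq fA$. By Lemma~\ref{l:prime}(i), $\{\bar f,\OO(X)\}\subseteq\bar f\,\OO(X)$. This contradicts Lemma~\ref{l:color}, so $I_k\ne0$.

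Define $Z_k$ by~\eqref{eq:Z}. It has rank at most one by Lemma~\ref{l:qnondeg}. The ideal $I_k$ is homogeneous and stable under conjugation by $x_j$, $j\ne k$. As in Lemma~\ref{l:unfreeze}, it is therefore generated by a nonzero prime ideal of the commutative algebra $\Bbbk[Z_k]$. Since $\Bbbk$ is algebraically closed, $I_k=(y-\gamma)\LL_k$, where $b_k$ is the generator of $Z_k$ with $d_k>0$. The element $y$ is central in $\LL_k$, and $yf=q^{d_k}fy$.

Conjugation by $y$ preserves $A_k$ and has distinct eigenvalues on the spaces $f^i\LL_k$. So $A_k$ is the sum of its intersections with these spaces. Let $f^{-N}h\in A_k$ with $h\in\LL_k$ and $N>0$. For $0\le i<N$,
\[
f^{-1}\,(f^{-i}hf^{i})=f^{N-1-i}\,(f^{-N}h)\,f^{i}\in A_k.
\]
Thus $f^{-i}hf^i\in I_k$, that is, $h$ is divisible by $q^{-id_k}y-\gamma$. These $N$ central elements of $\LL_k$ are pairwise comaximal, so $h$ is divisible by their product. It remains to note that
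\[
f^{-N}\prod_{i=0}^{N-1}\bigl(q^{-id_k}y-\gamma\bigr)=\bigl(f^{-1}(y-\gamma)\bigr)^N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:quantum}]
We first show that
\begin{equation}\label{eq:qglue}
A=\mathcal B\cap\bigcap_{k>\ell}A_k.
\end{equation}
Let $a$ lie in the right-hand side. By Lemma~\ref{l:qorbit}, there is a monomial $F$ in the $f_i$ with $Fa\in A$; choose one of the least degree. If $F=x_kF'$ for some $k>\ell$, then $Fa\in x_kA_k\cap A=x_kA$ by~\eqref{eq:sat}, and so $F'a\in A$. Hence $F=1$, which proves~\eqref{eq:qglue}.

Now let $j\le\ell$ be a mutable index of $\mathcal N$. The monomial $y_j$ commutes with $\varphi_h$ for $h\ne j$ but not with $\varphi_j$. It has weight zero, so it commutes with all $t^\mu$. Written in the variables $x_1,\dots,x_n$, and inverted if necessary, it has an exponent $b_j$ with $b_j\Omega=d_j\varepsilon_j$ and $d_j>0$. Together with the vectors $b_k$ of Lemma~\ref{l:qunfreeze}, these rows form the exchange matrix of a quantum seed with $\rank G$ frozen variables.

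Apply Proposition~\ref{p:bound} to $\mathcal N$ and adjoin the elements $t^\mu$. We find that $\mathcal B$ is the intersection of the rings $\LL_k[x_k]$ for the frozen $k\le\ell$ and of the rings generated by $\LL_k$, $x_k$ and $x_k^{-1}(x^{b_k}-\gamma)$, with suitable $\gamma\in\Bbbk^*$, for the mutable $k\le\ell$. By Lemma~\ref{l:qunfreeze}, the rings $A_k$ with $k>\ell$ have the latter form too. The rows $b_k$ are linearly independent, so we can rescale the variables to make each constant $\gamma$ equal to the constant $\gamma_k$ in~\eqref{eq:qmut}. Then~\eqref{eq:qglue} reads $A=\bigcap_k\RR_k$, and Proposition~\ref{p:bound} completes the proof.
\end{proof}

\section{Selected examples}\label{s:ex}
In both examples $B$ consists of upper triangular matrices, and the variables are listed up to constant factors.

\subsection{The space $\SL_3/\SO_3$}
This is a known case (see~\cite{Ye}). The space consists of the symmetric matrices $(z_{ij})$ of determinant one. The marked variables are $f_1=z_{33}$ and $f_2=z_{22}z_{33}-z_{23}^2$. For the reduced word $(2,1,2)$, formula~\eqref{eq:lift} gives
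\[
x_1=z_{23},\qquad x_2=z_{13},\qquad x_3=z_{12}z_{23}-z_{13}z_{22}.
\]
The variables $x_2$ and $x_3$ are frozen, and the exchange relations are
\begin{align*}
x_1\cdot(z_{12}z_{33}-z_{13}z_{23})&=f_1x_3+f_2x_2,\\
f_1\cdot z_{22}&=f_2+x_1^2,\\
f_2\cdot(z_{11}z_{23}^2-2z_{12}z_{13}z_{23}+z_{13}^2z_{22})&=x_1^2+f_1x_3^2.
\end{align*}

\subsection{The space $\Sp_6/(\Sp_2\times\Sp_4)$}
This space consists of the decomposable bivectors $(p_{ij})\in\bigwedge^2\C^6$ with $p_{16}+p_{25}+p_{34}=1$. The only marked variable is $f=p_{56}$, and the orbit $T\cdot o$ consists of the points
\[
f\,\Bigl(\varepsilon_5+\frac{\varepsilon_1}{2f}\Bigr)\wedge\Bigl(\varepsilon_6-\frac{\varepsilon_2}{2f}\Bigr),\qquad f\in\C^*.
\]
Take the reduced word $(2,1,3,2,3,1,2)$ for $w$, where $\alpha_3$ is the long simple root, and put $h:=p_{16}+p_{25}-\frac12$. Formula~\eqref{eq:lift} gives
\begin{gather*}
x_1=p_{46},\qquad x_2=p_{45},\qquad x_3=p_{36}p_{46}+p_{26}p_{56},\qquad x_4=p_{24}p_{56}-hp_{46},\\
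x_5=p_{12}p_{56}+p_{13}p_{46}+p_{23}p_{45}+\tfrac14,\qquad x_6=p_{16}-\tfrac12,\qquad x_7=h+2p_{12}p_{56}.
\end{gather*}
The variables $x_5$, $x_6$ and $x_7$ are frozen. The exchange relation that Lemma~\ref{l:unfreeze} predicts at $f$ is
\[
f\cdot(p_{24}+2p_{12}p_{46})=x_1x_7+x_4.
\]

\begin{thebibliography}{99}
\bibitem{BFZ} A. Berenstein, S. Fomin and A. Zelevinsky, Cluster algebras III: Upper bounds and double Bruhat cells, \emph{Duke Math. J.} \textbf{126} (2005), 1--52.
\bibitem{BS} A. Berenstein and K. Schmidt, Factorizable module algebras, \emph{Int. Math. Res. Not.} (2019).
\bibitem{BZ} A. Berenstein and A. Zelevinsky, Quantum cluster algebras, \emph{Adv. Math.} \textbf{195} (2005), 405--455.
\bibitem{Br} M. Brion, The total coordinate ring of a wonderful variety, \emph{J. Algebra} \textbf{313} (2007), 61--99.
\bibitem{DCP} C. De Concini and C. Procesi, Complete symmetric varieties, in \emph{Invariant Theory}, Lecture Notes in Math. \textbf{996}, Springer, 1983, 1--44.
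\bibitem{Dr} V. Drinfeld, On Poisson homogeneous spaces of Poisson--Lie groups, \emph{Theoret. and Math. Phys.} \textbf{95} (1993), 524--525.
\bibitem{EL1} S. Evens and J.-H. Lu, On the variety of Lagrangian subalgebras, I, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{34} (2001), 631--668.
\bibitem{EL2} S. Evens and J.-H. Lu, Poisson geometry of the Grothendieck resolution of a complex semisimple group, \emph{Mosc. Math. J.} \textbf{7} (2007), 613--642.
\bibitem{FZ} S. Fomin and A. Zelevinsky, Double Bruhat cells and total positivity, \emph{J. Amer. Math. Soc.} \textbf{12} (1999), 335--380.
\bibitem{FL} P. Foth and J.-H. Lu, A Poisson structure on compact symmetric spaces, \emph{Comm. Math. Phys.} \textbf{251} (2004), 557--566.
\bibitem{Francone} L. Francone, Minimal monomial lifting of cluster algebras and branching problems, preprint, 2023.
\bibitem{Fraser} C. Fraser, Quasi-homomorphisms of cluster algebras, \emph{Adv. in Appl. Math.} \textbf{81} (2016), 40--77.
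\bibitem{GLS} C. Geiss, B. Leclerc and J. Schr\"oer, Kac--Moody groups and cluster algebras, \emph{Adv. Math.} \textbf{228} (2011), 329--433.
\bibitem{GSVb} M. Gekhtman, M. Shapiro and A. Vainshtein, \emph{Cluster Algebras and Poisson Geometry}, Math. Surveys Monogr. \textbf{167}, Amer. Math. Soc., 2010.
\bibitem{GSVp} M. Gekhtman, M. Shapiro and A. Vainshtein, A plethora of cluster structures on $\GL_n$, \emph{Mem. Amer. Math. Soc.} \textbf{297} (2024).
\bibitem{GYq} K. Goodearl and M. Yakimov, Quantum cluster algebra structures on quantum nilpotent algebras, \emph{Mem. Amer. Math. Soc.} \textbf{247} (2017).
\bibitem{GYp} K. Goodearl and M. Yakimov, Cluster algebra structures on Poisson nilpotent algebras, \emph{Mem. Amer. Math. Soc.} \textbf{290} (2023).
\bibitem{GHK} M. Gross, P. Hacking and S. Keel, Birational geometry of cluster algebras, \emph{Algebr. Geom.} \textbf{2} (2015), 137--175.
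\bibitem{HK} I. Heckenberger and S. Kolb, Right coideal subalgebras of the Borel part of a quantized enveloping algebra, \emph{Int. Math. Res. Not.} (2011), 419--451.
\bibitem{Jo} A. Joseph, \emph{Quantum Groups and Their Primitive Ideals}, Springer, 1995.
\bibitem{KZ} M. Kogan and A. Zelevinsky, On symplectic leaves and integrable systems in standard complex semisimple Poisson--Lie groups, \emph{Int. Math. Res. Not.} (2002), 1685--1702.
\bibitem{Le1} G. Letzter, Harish-Chandra modules for quantum symmetric pairs, \emph{Represent. Theory} \textbf{4} (2000), 64--96.
\bibitem{Le2} G. Letzter, Quantum symmetric pairs and their zonal spherical functions, \emph{Transform. Groups} \textbf{8} (2003), 261--292.
\bibitem{Oya} H. Oya, A note on cluster structure of the coordinate ring of a simple algebraic group, preprint, 2025.
\bibitem{Po} V. Popov, Contraction of the actions of reductive algebraic groups, \emph{Math. USSR-Sb.} \textbf{58} (1987), 311--335.
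\bibitem{QY} F. Qin and M. Yakimov, Partially compactified quantum cluster structures on simple algebraic groups and the full Berenstein--Zelevinsky conjecture, preprint, 2025.
\bibitem{Ti} D. Timashev, \emph{Homogeneous Spaces and Equivariant Embeddings}, Encyclopaedia Math. Sci. \textbf{138}, Springer, 2011.
\bibitem{V} D. Voloshyn, Multiple generalized cluster structures on $D(\GL_n)$, \emph{Forum Math. Sigma} \textbf{11} (2023), e46.
\bibitem{Ya} M. Yakimov, A classification of $H$-primes of quantum partial flag varieties, \emph{Proc. Amer. Math. Soc.} \textbf{138} (2010), 1249--1261.
\bibitem{Ye} J. Y. Ye, Cluster structures on $\SL_n/\SO_n$, arXiv:2607.14634.
\end{thebibliography}

\end{document}
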